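\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\bq}{\mathbf{q}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{A sharp bound for small eigenvalue moments of the two-dimensional Schr\"odinger operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For $d=2$ and all sufficiently small $\gamma>0$ we prove that the best constant in the Lieb-Thirring inequality equals the one-bound-state constant, as Lieb and Thirring conjectured.
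\end{abstract}

\section{Introduction}
The Lieb-Thirring inequalities \cite{LT} control the negative eigenvalues $-E_1\le -E_2\le\ldots$ of $-\Delta-V$ on $L^2(\R^d)$ by
\begin{equation}\label{LT}
\sum_i E_i^\gamma\le L_{\gamma,d}\int V_+^{\gamma+d/2}\,dx .
\end{equation}
The best constant $L_{\gamma,d}$ is at least the semiclassical constant. It is also at least the best constant $L^{(1)}_{\gamma,d}$ in the bound for $E_1^\gamma$ alone. It was conjectured in \cite{LT} that the larger of the two is the true value.

For $\gamma\ge3/2$ the semiclassical constant is sharp \cite{LT,AL,LW}. The first case in which a single bound state beats it and is optimal, $d=1$ and $\gamma=1/2$, was settled by Hundertmark, Lieb and Thomas \cite{HLT}. The one-dimensional problem was recently completed by Read and Schulz \cite{RS} for $\gamma=1$ and in \cite{OAI} for $1/2<\gamma<3/2$. For $d\ge2$ and $0<\gamma<3/2$ no sharp constant appears in the literature.

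In the plane the conjecture predicts $L_{\gamma,2}=L^{(1)}_{\gamma,2}$ for $0<\gamma\le1$. This equality fails for $\gamma>1$ \cite{FGL}. The closest earlier work is that of Baur \cite[Theorem 1.1 and its corollary]{Baur}, who shows that for $\gamma\to0$
\begin{equation}\label{baur}
\frac1{4\pi e\gamma}\le L^{(1)}_{\gamma,2}\le\frac{1+o(1)}{4\pi e\gamma},
\qquad L_{\gamma,2}\le\frac{1+o(1)}{4\pi\gamma}.
\end{equation}
The last bound comes from Lieb's method \cite{Lieb}. Removing the factor $e$ is posed there as an open problem. We prove that the two constants are equal on a whole interval $0<\gamma\le\gamma_0$. We do not compute $\gamma_0$, and the range $\gamma_0<\gamma\le1$ remains open.

The difficulty is that any number of distant optimal wells, of any sizes, nearly saturate (\ref{LT}). One must find the sign of their exponentially small interaction, and no fixed error per well can be tolerated. The sign will come from the monotonicity of Birman-Schwinger operators found in \cite{HLT}, in the form given to it in \cite{HLW}: lowering the energy amounts to averaging over unitary conjugations. In the plane this follows from a formula of Grosswald and Ismail for Bessel functions \cite{Gr,Is}. The part of the potential that does not form wells is smoothed on its own length scale, in the spirit of Cwikel \cite{Cw}.

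\section{Proof of the main result}\label{sec2}
\begin{theorem}\label{main}
There is $\gamma_0>0$ such that for $0<\gamma\le\gamma_0$ and all real $V\in L^{1+\gamma}(\R^2)$
\[
\sum_iE_i^\gamma\le L^{(1)}_{\gamma,2}\int V_+^{1+\gamma}\,dx .
\]
That is, $L_{\gamma,2}=L^{(1)}_{\gamma,2}$.
\end{theorem}

By the minmax principle and monotone approximation we may assume that $V\ge0$ has bounded support and takes finitely many values. Put $\mu=e^s$ and $\phi(s)=e^{2\gamma s}$. Let $G=G_s=(-\Delta+\mu^2)^{-1}$, with kernel $G(|x-y|)=K_0(\mu|x-y|)/2\pi$. For real $g\in L^2(\{V>0\})$ let
\[
\|g\|_G^2=\langle g,Gg\rangle,\qquad \|g\|_V^2=\int g^2/V,\qquad \cM[g]=\|g\|_G^2-\|g\|_V^2 .
\]
By the Birman-Schwinger principle $\sum E_i^\gamma=\int\phi'(s)N(s)\,ds$, where $N(s)$ is the number of eigenvalues of $\sqrt VG\sqrt V$ above one. The \emph{level} of a potential is $\frac12\log E_1$. The definition of $L^{(1)}=L^{(1)}_{\gamma,2}$ gives, for every potential $v\ge0$,
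\begin{equation}\label{one}
\|\sqrt vG\sqrt v\|^{1+\gamma}\le L^{(1)}\mu^{-2\gamma}\int v^{1+\gamma}.
\end{equation}

A toy model explains the plan. If $V$ consisted of point-like wells at $x_a$ with levels $S_a$, then $N(s)$ would count the eigenvalues above one of a matrix with diagonal entries $1+2\gamma(S_a-s)$ and off-diagonal entries $2\gamma K_0(\mu|x_a-x_b|)$. Increasing $s$ shifts this matrix and averages it over unitaries. The weight $\phi$ uses up only the averaging on scales below $e^{-1/2\gamma}/\mu$, that is, inside the wells. The rest of the averaging is a gain. We shall dominate $\sqrt VG\sqrt V$ by an operator of this kind, with errors smaller than the gains.

\paragraph{Conventions.}
We fix a small number $c>0$, then $0<\delta\ll c$, and, at the very end, an integer $J$. Constants $C$ may depend on these, but not on $\gamma$ or $V$. We write $\Pi$ for any bound $C\gamma^{-n}$ with an absolute exponent $n$. We write $\eps$ for any bound that is $O(\gamma^n)$ for every $n$. Throughout, $\gamma$ is small. Put
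\[
\eta=\exp(-\gamma^{-1/2}),\quad H=\gamma^{-21/20},\quad W_j=100^j\gamma^{-5/4},\quad \kappa(R)=(1+R)^{-1/2}e^{-R}.
\]
Note that $e^{-\gamma H/4}$ and $\eta^{1/2}e^{C\gamma W_J}$ are of type $\eps$. The \emph{mass} of a potential is its integral.

\subsection*{The wells}
We remove pieces from $V$ one at a time, and write $V'$ for what is left. Let $n$ be an integer and $r=e^{-n}$. The pair $(x,n)$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] the integral of $V'^{1+\gamma}$ is at most $20\gamma r^{-2\gamma}$ over $B(x,2r)$, and at most $\gamma r^{-2\gamma}$ over $B(x,re^{4c/\gamma})\setminus B(x,r)$;
\item[(A2)] $\min_{t\in\R}\int_{B(x,2r)}V'|u-t|^2\le10^{-3}\int_{B(x,2r)}|\nabla u|^2$ for all $u$;
\item[(A3)] $V'$ has mass at least $4\pi\gamma(1-c/10)$ in $B(x,re^{-3c/4\gamma})$;
\item[(A4)] $B(x,2r/\eta)$ meets no disc $B'_b$ of an earlier well $b$ with $n_b\le n+10W_0$.
\end{itemize}
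Let $n$ run from $+\infty$ to $-\infty$. As long as there is an admissible pair $(x_a,n_a)$ with $n_a=n$, create a \emph{well} $a$ as follows. Put $d_a(y)=|y-x_a|$ and $B'_a=B(x_a,2r/\eta)$. By (A1) and H\"older's inequality $V'$ has mass at most $C\gamma$ in $B_a'$. Averaging over the radius, we find $r_a\in[r,2r]$ such that $B_a=B(x_a,r_a)$ satisfies
\begin{equation}\label{radius}
\int_{B_a}V'\log^2(1-d_a/r_a)\le C\gamma .
\end{equation}
The \emph{core} of $a$ is the restriction of $V'$ to $B_a\cap\{V'\le e^{2n+6H}\}$. Let $S_a^0$ be its level. Wells are either bare or dressed. We call $a$ \emph{bare} if some earlier dressed well $b$ has
\[
|S_a^0-S_b^0|\le1,\qquad d_{ab}:=|x_a-x_b|\le e^{-10-S_b^0}.
\]
Otherwise $a$ is \emph{dressed} and receives a \emph{tail} $V_a^{\rm t}$. This is the restriction of $V'$ to the set outside $B_a$ where
\[
V'\le T_a:=\eta\,d_a^{-2}\exp(-10^6e^{S_a^0}d_a).
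\]
Let $V_a$ be the sum of core and tail, and subtract it from $V'$. Let $S_a$ be its level, and put $\mu_a=e^{S_a}$, $\phi_a=\phi(S_a)$ and $t_a=2\gamma(S_a-s)$.

By (A1) the part of $V'$ in $B_a$ that exceeds $e^{2n+6H}$ has mass $\eps$. So each core has mass at least $12\gamma$, and the process stops. Let $V_0$ be the final $V'$.

\begin{lemma}[One well]\label{well}
\begin{itemize}
\item[(a)] $n_a-\frac1{2\gamma}+\frac{2c}{3\gamma}\le S_a\le n_a-\frac1{4\gamma}$ and $0\le S_a-S_a^0\le\frac1{10}$. If $\mu r_a\ge1$, then $\|\sqrt{V_a}G\sqrt{V_a}\|\le0.6$.
\item[(b)] With $\bar u$ the mean of $u$ on $B_a$,
\begin{gather*}
\int V_a^{\rm t}|u-\bar u|^2\le\eta\Pi\int e^{-10^5\mu_ad_a}|\nabla u|^2,\\
V_a^\perp[u]:=\min_t\int V_a|u-t|^2\le\int\varpi_a|\nabla u|^2 .
\end{gather*}
Here $\varpi_a=10^{-3}1_{B(x_a,2e^{-n_a})}$, plus $\eps e^{-10^5\mu_ad_a}$ if $a$ is dressed.
\item[(c)] Let $g_a=V_a\varphi$, where $\varphi>0$ is the ground state of $-\Delta-V_a$, normalized by $\partial_s\|g_a\|_G^2=-2\gamma$ at $s=S_a$. Then $w_a:=(\int g_a)^2=4\pi\gamma(1+O(\eps))$, $\|g_a\|_V\le C$ and $g_a\le C\gamma^{-1/2}V_a$.
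\item[(d)] Let $\mu r_a\le1$ and $S_a\le s+W_J$. If $g^\perp$ lives on $\{V_a>0\}$ and has integral zero, then
\[
\cM[qg_a+g^\perp]\le\big(t_a+o(1)\min(t_a^2,1)\big)q^2-0.9\,\|g^\perp\|_V^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Use the core on the disc in (A3) as a trial function $g$, together with $K_0(r)\ge\log(1/r)$. This gives the lower bound for $S_a^0\le S_a$. The upper bound for $S_a$ and the norm bound follow from (A1), (\ref{baur}) and (\ref{one}), because $20/4\pi e<0.59$.

At $s=S_a$, H\"older's inequality gives $\int V_aG(|\cdot-y|)^2\le C/\gamma$. Since $\varphi=Gg_a$, we get $\|\varphi\|_\infty\le C\gamma^{-1/2}\|g_a\|_V$. Also $\|g_a\|_V^2\le\|\varphi\|_\infty\int g_a$. Hence $\|g_a\|_V\le C\gamma^{-1/2}\int g_a$, and the tail carries a fraction $\eps$ of $\int g_a$. Now (c) follows from
\begin{equation}\label{dG}
|2\pi\partial_sG(d)+1|+|\partial_s^2G(d)|\le C\min(1,\mu d).
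\end{equation}
The same argument shows that the Birman-Schwinger norm of the core decreases at a rate at least $\gamma/C$ on $[S_a^0,S_a^0+1]$. That of the tail is $\eps$, by (\ref{one}). This completes (a).

The first inequality in (b) is Poincar\'e's inequality on dyadic annuli, of which $O(1/\gamma)$ lie between $r_a$ and $1/\mu_a$. The second follows from it and (A2), since the optimal $t$ for the core satisfies $|t-\bar u|^2\le\Pi\int_{B(x_a,2e^{-n_a})}|\nabla u|^2$.

For (d), note that $\cM(g_a,\cdot)=\langle g_a,(G_s-G_{S_a})\,\cdot\rangle$. With $\tau=\min(1,|S_a-s|)$, (\ref{dG}) gives
\[
|\cM[g_a]-t_a|\le C\gamma\tau^2(\mu r_a+\eps),\qquad |\cM(g_a,g^\perp)|\le C\gamma\tau(\mu r_a+\eps)\|g^\perp\|_V .
\]
Here $\mu r_a\le\eps$ unless $|t_a|\ge1/3$. Finally $\|g^\perp\|_G^2\le2\cdot10^{-3}\|g^\perp\|_V^2$, by (b) and duality.
\end{proof}

Dressed wells are \emph{sparse}: a square of side $1/\mu$ contains at most $C$ of them with $|S_a-s|\le1$. We use this often without comment.

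Now fix $j\in\{1,\dots,J\}$ and put $W=W_j$. A well $b$ is \emph{dissolved} if some earlier well $a$ has $B_a'\cap B_b'\ne\emptyset$ and $n_a\le n_b+10W$. Otherwise it is \emph{kept}. The part of a dissolved well where $V_b\le\eta e^{2n_b}$ is its \emph{dust}. It includes the tail and has mass at most $\eta\Pi$. Let $U$ be $V_0$ plus the other parts of the dissolved wells, and let $h=\frac12\log U$ be its \emph{height}. For a kept well $b$ the construction gives, on $\{U>0\}$,
\begin{equation}\label{U}
h\ge n_b+3H\ \text{ in }B_b,\qquad U\ge T_b\ \text{ outside $B_b$ if $b$ is dressed}.
\end{equation}
Put
\[
I=\frac1{4\pi e\gamma}\int U^{1+\gamma},\qquad M_j=\sum_{a\ \rm dissolved}\phi_a,\qquad M_*=\sum_{a\ \rm kept,\ bare}\phi_a ,
\]
and $M_0=0$. Then $M_j\le CI$. Since the supports are disjoint, (\ref{baur}) gives
\begin{equation}\label{budget}
I+\sum_{a\ \rm kept}\phi_a\le L^{(1)}\int V^{1+\gamma}.
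\end{equation}
For kept $a$ let $m_a$ be the mass of $U$ in $(B_a'\setminus B_a)\cap\{h\le n_a+4W\}$. This part of $U$ was still in $V'$ when $a$ was created. The part of it with $U\le\eta^4e^{2n_a}$ has mass $\eps$, and is absent if $a$ is dressed. Summing a geometric series over $n_a$ at each point, we get
\begin{equation}\label{ma}
m_a\le C\gamma,\qquad\sum\phi_am_a\le CI+\eps M_* .
\end{equation}

\subsection*{The comparison operator}
The operator $K=K(s)$ acts on $\R^{\{\text{kept wells}\}}\oplus L^2(\{U>0\})$. Each index $i$ has a position $x_i$, a radius $r_i$, a weight $w_i$ and a label $l_i$. For a well these are $x_a$, $r_a$, $w_a$, $S_a$. For a point $y$ they are $y$, $(\eta/U(y))^{1/2}$, $(1+\gamma^{1/3})U(y)$, $h(y)$. Put
\[
D_{ii'}^2=|x_i-x_{i'}|^2+r_i^2+r_{i'}^2,\qquad A_{ii'}=\sqrt{w_iw_{i'}}\,G(D_{ii'}).
\]
Then $A_{ii'}=\langle Y_i,Y_{i'}\rangle$ in $L^2(\R_+\times\R^2,e^{-\mu^2t}dt\,dx)$, where
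\[
Y_i=\sqrt{w_i}\,e^{-r_i^2/4t}e^{t\Delta/2}\delta_{x_i}.
\]
Let $k(t)=(1-|t|)_+^3(1+3|t|)$ be Wendland's function \cite{We}. Its Fourier transform is $48\xi^{-5}(2\xi+\xi\cos\xi-3\sin\xi)\asymp(1+|\xi|)^{-4}$. Define
\[
K^0_{ii'}=k\big((l_i-l_{i'})/W\big)(1+\vartheta_{ii'})A_{ii'},
\]
where $\vartheta_{ii'}=\gamma^5$ if $i,i'$ are both points or both bare wells, and $\vartheta_{ii'}=0$ otherwise. This kernel is positive semidefinite.

We need two small corrections. The first records that a well is repelled by its neighbours. Fix a smooth $0\le\omega\le1$, equal to $1$ on $[-2,2]$ and to $0$ outside $[-3,3]$. For $n\in\mathbb Z$, pick in each square of the grid $e^{-n}\mathbb Z^2$ the two wells, kept or not, with the smallest levels $S_a\ge n-5$, or as many as there are. Call the set of picked wells $\cO_n$, and put $c_{na}=(S_a-n+6)^{-1}$. For kept dressed wells $b,b'$ define
\begin{gather*}
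\cB_{bb'}=\sum_n\sum_{a\in\cO_n}c_{na}v_{na}(b)v_{na}(b'),\\
v_{na}(b)=\omega(S_b-n)\langle g_a,G_{S_b}g_b\rangle1_{a\ne b}.
\end{gather*}
Cores are small and tails decay fast. So if $|S_b-s|\le10$ and $S_a\ge s-10$, Lemma \ref{well}(c) gives
\begin{equation}\label{far}
\frac\gamma C\kappa(\mu d_{ab})\le\langle g_a,Gg_b\rangle\le\Pi\kappa(\mu d_{ab}),\qquad
|\partial_s\langle g_a,Gg_b\rangle|\le\Pi e^{-\mu d_{ab}/2}.
\end{equation}
With $S_{ab}=\min(S_a,S_b)$ and $R_{ab}=e^{S_{ab}}d_{ab}$ it follows that
\begin{equation}\label{Bab}
0\le\cB_{ab}\le\Pi(1+R_{ab})^2e^{-R_{ab}},\qquad\cB_{ab}=0\ \text{ if }|S_a-S_b|>6 .
\end{equation}
Put $\cG=\sum\phi_b\cB_{bb}$ and $\cR=I+M_*+\cG$. For any well $a$ let
\[
\rho_a=\max\{e^{-3\mu_ad_{ab}}/(2+S_b-S_a):\ b\ne a,\ S_b\ge S_a-1\},
\]
with $\max\emptyset=0$. Take $n=\lfloor S_a\rfloor$. The square containing such a $b$ contains a member of $\cO_n\setminus\{a\}$ of level at most $S_b$. So by (\ref{far})
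\begin{equation}\label{rho}
\sum_{a\ \rm kept}\phi_a\rho_a\le\Pi\cG+M_*,\qquad\sum_{{\rm all}\ a}\phi_a\rho_a\le\Pi\cR .
\end{equation}

The second correction accounts for the shape of the wells. For different kept dressed wells with $|S_a-S_b|\le2$ put $\theta_{ab}(s)=\langle g_a,Gg_b\rangle/A_{ab}-1$, and otherwise $\theta_{ab}=0$. Then
\begin{equation}\label{theta}
|\theta_{ab}|+|\partial_s\theta_{ab}|\le\eps\qquad\text{for }|s-S_{ab}|\le3 .
\end{equation}
Indeed, the cores have radius at most $\eta\min(d_{ab},1/\mu)$, and the tails carry a fraction $\eps$ of $g_a$ and $g_b$ even with the weight $e^{10\mu d}$. Moreover $\partial_s\log G(d)=-\psi(\mu d)$, where $\psi(r)=rK_1(r)/K_0(r)$ obeys $|\psi'(r)|\le C(1+1/r)$.

Let $\beta$ be a large fixed power of $\gamma$, to be chosen in Section \ref{sec5}. For different kept dressed wells put
\[
\cL_{ab}(s)=\omega\big((S_{ab}-s)_+\big)A_{ab}(s)\Big(\theta_{ab}(S_{ab})-\frac{\beta\cB_{ab}}{A_{ab}(S_{ab})}\Big).
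\]
All other entries of $\cL$ and $\cB$ are zero. Let $\Lambda(t)=e^t$ for $t\le0$ and $\Lambda(t)=1+t+\frac c8\frac{t^2}{1+t}$ for $t\ge0$. Given numbers $e_a\ge0$, we define $K$ to be $K^0+\cL$ with the diagonal entries of the wells replaced by
\begin{gather*}
K_{aa}=\pi_a\Lambda(t_a)+e_a\omega(s-S_a),\\
\pi_a=1-\beta\cB_{aa}+C_1\gamma^{1/2}m_a+3\gamma^51_{a\ \rm bare},
\end{gather*}
where $C_1$ is a large constant. By Lemma \ref{well}(a), $K_{aa}-K^0_{aa}\ge c\min(1,1/\mu r_a)$. By (\ref{Bab}) and (\ref{theta}), $\sum_b|\cL_{ab}|\le\beta\Pi\min(1,1/\mu r_a)$. Hence $K\ge0$. Let $P=1(K>1)$ and $Q=1-P$.

The theorem rests on the next three statements.

\begin{theorem}[Domination by $K$]\label{dom}
There are numbers $e_b\ge0$ such that
\[
\sum\phi_be_b\le C\gamma^{1/2}I+\gamma\beta\cG+\eps\cR,\qquad
\sum_iE_i^\gamma\le\int\phi'\tr P\,ds+\eps\cR .
\]
\end{theorem}

\begin{lemma}[Monotonicity]\label{mono}
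With the gain $\cD\ge0$ defined in (\ref{D}) below,
\[
\int\phi'\tr P\,ds\le\sum_{a\ \rm kept}(\pi_a+Ce_a)\phi_a+(1+C\gamma^{1/3})I+\eps\cR-\cD/C .
\]
\end{lemma}

\begin{lemma}[Size of the gain]\label{gain}
We have
\begin{gather*}
I\le C\gamma^{-1/4}\cD+CM_j,\qquad M_*\le C\gamma^{-3}\cD+CM_j,\\
M_{j-1}\le C\gamma^{-1/4}\cD+\eps M_j .
\end{gather*}
\end{lemma}

We first draw the conclusion and prove them afterwards.

\begin{proof}[Proof of Theorem \ref{main}]
By these statements, (\ref{budget}) and (\ref{ma}),
\begin{align*}
\sum E_i^\gamma-L^{(1)}\int V^{1+\gamma}
&\le C\gamma^{1/3}I+C\gamma^5M_*-\tfrac12\beta\cG-\cD/C\\
&\le C\gamma^{1/3}M_j-C^{-1}\big(\gamma^{1/4}M_{j-1}+\beta(\cG+M_*)\big).
\end{align*}
Suppose the left side is positive. The wells do not depend on $j$, and we may use every $j\le J$. We obtain $M_1>0$ and $M_j\ge\gamma^{-1/13}M_{j-1}$. For $j=1$ we also obtain $\cG+M_*\le M_1/\beta$. A well that is kept for $j=1$ and dissolved for $j=J$ has $\rho_a\ge1/CW_J$. So (\ref{rho}) gives $M_J\le\Pi\beta^{-1}M_1$, and therefore $\gamma^{-(J-1)/13}\le\Pi/\beta$. The exponents in $\Pi$ and $\beta$ do not depend on $J$. For $J$ large and $\gamma$ small this is a contradiction.
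\end{proof}

\section{Proof of the monotonicity lemma}
We write $\circ$ for the entrywise product of kernels. The formula of Grosswald and Ismail \cite{Gr,Is} states that
\[
\psi(r)=\frac{rK_1(r)}{K_0(r)}=\frac4{\pi^2}\int_0^\infty\frac{r^2}{r^2+z^2}\,\frac{dz}{z\,|H_0^{(1)}(z)|^2},
\]
where $H_0^{(1)}$ is the Hankel function. Insert $\frac{r^2}{r^2+z^2}=\int_0^\infty(1-e^{-ur^2/z^2})e^{-u}du$ and $|H_0^{(1)}(z)|=\frac2\pi\log(1/z)+O(1)$ for $z\to0$. We get a positive measure $\nu$ with
\begin{gather*}
\psi(r)=\int_0^\infty(1-e^{-r^2/\varrho^2})\,d\nu(\varrho),\\
\nu\big((0,e^{-L}]\big)=L^{-1}+O(L^{-2})\quad(L\to\infty).
\end{gather*}
Define $\ell$ by $\nu((0,\ell])=2\gamma$, so that $\ell\asymp e^{-1/2\gamma}$. Then $2\gamma-\psi=2\gamma\tilde k-\psi_2$ with
\[
\tilde k(r)=\frac1{2\gamma}\int_0^\ell e^{-r^2/\varrho^2}d\nu\le e^{-r^2/\ell^2},\qquad
\psi_2(r)=\int_\ell^\infty(1-e^{-r^2/\varrho^2})\,d\nu .
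\]
Moreover
\begin{equation}\label{kt}
2\gamma\log\tfrac1r-1\le2\gamma\tilde k(r)K_0(r)\le\big(2\gamma\log\tfrac1r-1\big)_++\sqrt\gamma .
\end{equation}
The lower bound uses $\psi_2\ge0$ and $rK_1\le1$. The upper bound is clear for $r\ge\ell/\sqrt\gamma$. For smaller $r$ it follows from $2\gamma(1-\tilde k(r))\ge(1-e^{-1/\gamma})\nu((0,\sqrt\gamma r])$.

The function $\Theta=\tr(K-1)_+$ is locally Lipschitz, with $\Theta'=\tr PK'$ almost everywhere. It vanishes for large $s$ and grows at most linearly as $s\to-\infty$. Since $\tr P=\tr PK-\Theta$, integration by parts gives
\begin{equation}\label{ibp}
\int\phi'\tr P\,ds=\int\phi'\tr P\big(K+K'/2\gamma\big)\,ds .
\end{equation}
Let $K^{\rm o}$ be $K$ without the diagonal entries of the wells. Apart from the derivative of the cutoff in $\cL$, we have $(K^{\rm o})'=-\psi(\mu D)\circ K^{\rm o}$. So $K^{\rm o}$ enters (\ref{ibp}) through $\tilde k(\mu D)\circ K^{\rm o}-\psi_2(\mu D)\circ K^{\rm o}/2\gamma$.

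The term with $\psi_2$ has a sign. Let $b$ be a bounded complex multiplication operator. It is normal, so $\tr PbQb^*=\tr QbPb^*$. Since $QK\le Q$ and $P\le PK$,
\[
\tr PbKb^*\le\tr PbPKb^*+\tr QbPb^*\le\tr|b|^2PK .
\]
Take $b_i=\alpha_ie^{\mathrm i\xi\cdot x_i}$ with $\alpha_i=e^{-\mu^2r_i^2/\varrho^2}$, and average over Gaussian $\xi$. As $(PK)_{aa}\ge P_{aa}K_{aa}$, we find
\[
\tr P\big((1-e^{-\mu^2D^2/\varrho^2})\circ K^{\rm o}\big)\ge\int(1-\alpha_y^2)(PK)(y,y)\,dy .
\]
Put $\sigma(y)=h(y)-1/2\gamma$ and
\[
\Xi(s)=\int_{\sigma(y)\le s-c/20\gamma}(PK)(y,y)\,dy .
\]
On this domain $\nu((\ell,\mu r_y])\ge\gamma/C$. Therefore $\tr P(\psi_2(\mu D)\circ K^{\rm o})\ge\gamma\,\Xi/C$.

Let $\tilde K\ge0$ be $\tilde k(\mu D)\circ K^0$ with the rows and columns of the wells with $t_a<c/2$ set to zero. The gain is
\begin{equation}\label{D}
\cD=\int\phi'\Big(\Xi+\tr Q\tilde K+\sum_a\min(t_a,c)_+Q_{aa}\Big)ds .
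\end{equation}

We check that the entries of $\tilde k(\mu D)\circ K^{\rm o}$ in the deleted rows contribute $\eps\cR$. They include all entries coming from $\cL$. If $t_a<c/2$, then $\mu r_a/\ell\ge e^{c/3\gamma}$ by Lemma \ref{well}(a), so these entries are doubly exponentially small. For an entry joining $a$ to a point $y$ use $|P(a,y)|\le K(y,y)^{1/2}$. The sum over $a$ is then at most $\eps U(y)K_0(\mu r_y)^{1/2}$, which integrates to $\eps I$. For an entry joining two wells with $S_a\le S_b\le S_a+W$ use $|P_{ab}|\le1$. The integral over $s$ is at most $\phi_a\exp(-e^{c/2\gamma})e^{-4\mu_ad_{ab}}$. A square of side $1/\mu_a$ contains at most $e^{3W}$ such $b$, since their discs are disjoint. So the total is $\eps\sum\phi_a\rho_a\le\eps\cR$.

The diagonal entry of a well enters (\ref{ibp}) as $\pi_a(\Lambda-\Lambda')(t_a)$, plus a term contributing at most $Ce_a\phi_a$. The function $\Lambda-\Lambda'$ vanishes for $t\le0$, and $\int\phi'(\Lambda-\Lambda')(t_a)\,ds=\phi_a$. By (\ref{kt}) and Lemma \ref{well}(a),
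\[
\pi_a(\Lambda-\Lambda')(t_a)-\tilde K_{aa}\ge\tfrac14\min(t_a,c)_+ .
\]
Thus what remains of $K+K'/2\gamma$ is $\tilde K$ plus a non-negative diagonal matrix. We write $P=1-Q$ in its trace. The terms with $Q$ give the last two terms of $\cD$. The terms with $1$ give $\sum\pi_a\phi_a$ and, by (\ref{kt}),
\[
\iint\phi'\tilde K(y,y)\,dy\,ds\le(1+C\gamma^{1/3})I .
\]
Here we used $\int\phi'(2\gamma(h-s)-1)_+ds=e^{2\gamma h-1}$ and $\eta^{-\gamma}=1+O(\sqrt\gamma)$.

Finally, the derivative of the cutoff in $\cL$ involves only wells with $S_a\ge s+2$. Since $|P_{ab}|\le\frac12(Q_{aa}+Q_{bb})$ for $a\ne b$, it contributes at most $\beta\Pi\cD$. This is absorbed, and Lemma \ref{mono} is proved. \qed

\section{The size of the gain}
We prove Lemma \ref{gain}. Put $M=K-1$. Since $K\ge0$, we have $M_+\le PK\le K$ and $M_-\le Q$.

\paragraph{Bare wells.}
Attach each bare well to a dressed well $b$ that made it bare. Let $a,a'$ be two kept members of the resulting group, which includes $b$. For $9\le S_b-s\le10$ we have $M_{aa},M_{a'a'}\le2\gamma(S_b-s+2)$ and $M_{aa'}\ge2\gamma(S_b-s+8)$. So $M$ has expectation at most $-\gamma$ in the normalized difference of the two basis vectors. Hence $Q_{aa}+Q_{a'a'}\ge\gamma$, and the pair contributes at least $\gamma^3\phi_b/C$ to $\cD$. Split each group into pairs. If a kept bare well is the only kept member of its group, then $b$ is dissolved. This proves the bound on $M_*$.

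\paragraph{Bad points.}
For $E\subset\{U>0\}$ let $\cost E=\gamma^{-1}\int_EU^{1+\gamma}$. A \emph{generation} is a set $\{i\delta/\gamma\le h<(i+1)\delta/\gamma\}$ with $i\in\mathbb Z$. For a point $y$ write $h=h(y)$, $\sigma=\sigma(y)$, $R_y=e^{-h+7c/\gamma}$ and $B_y=B(y,e^{-h+4\delta/\gamma})$. We call $y$ \emph{bad} if it belongs to a dissolved well, or if one of the following holds.
\begin{itemize}
\item[(i)] Some kept well has $d_a(y)\le e^{-h+0.4/\gamma}$ and $\sigma+c/5\gamma\le S_a\le\sigma+W/3$.
\item[(ii)] The part of $U$ in $B(y,R_y)$ with height in $[h-8c/\gamma,h+\delta/\gamma]$ has mass larger than $4\pi\gamma(1+40c)$.
\item[(iii)] Condition (i) fails, and $U$ has mass at most $4\pi\gamma(1-10\delta)$ in $B_y$.
\end{itemize}
We claim that these three sets have cost at most $C\gamma^{-1/4}\cD$. In the first two cases we treat one generation at a time, for $s$ in an interval of length at least $1/C\gamma$. These intervals have bounded overlap.

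(i) Let $c/20\gamma\le s-\sigma\le c/10\gamma$ on the generation. Assign each of its points of type (i) to one well $a$. Let $E_a$ be the set assigned to $a$, let $m$ be its mass, and let $v=\sqrt{U/m}\,1_{E_a}$. Then $M_{av}\ge C^{-1}\sqrt{m/\gamma}$. On the other hand, Cauchy-Schwarz for $M_+$ and $M_-$ gives
\[
M_{av}^2\le2K_{aa}\int_{E_a}(PK)(y,y)\,dy+2Q_{aa}.
\]
Here $K_{aa}\le C\gamma^{-1/4}$ and $t_a\ge c/5$. Sum over $a$ and integrate against $\phi'\,ds$.

(ii) Let $c/\gamma\le s-\sigma\le2c/\gamma$. Let $E$ be the set described in (ii), with mass $m$. On $E\times E$ the kernel of $K$ is at least $(1-21c)\sqrt{U(y)U(y')}/4\pi\gamma$. With $v$ as above,
\[
\int_E(PK)(y,y)\,dy\ge M_{vv}\ge cm/4\pi\gamma .
\]
By Besicovitch's theorem, such sets $E$ cover the points of type (ii) of the generation with bounded overlap. Sum and integrate as before.

(iii) Let $2\delta/\gamma\le\sigma-s\le3\delta/\gamma$. Take a smooth $0\le f\le1$, equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac14,\frac14]$. Put $f_i=f((l_i-s)/W)$. The reproducing kernel space of $k$ is $H^2(\R)$, so $k((l_i-l_{i'})/W)\ge f_if_{i'}/C$ as kernels. Also
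\[
\tilde k(\mu D)G(D)=\int_0^{\ell/\mu}e^{-D^2/\varrho^2}d\lambda(\varrho)
\]
for a positive measure $\lambda$. By (\ref{kt}) at $D=e^{-h}$, this measure gives weight at least $1/C\gamma$ to $\varrho\ge\gamma e^{-h}$. Writing each Gaussian as a convolution square, we obtain
\[
\tr Q\tilde K\ge\frac1C\iint\|Qv^{z,\varrho}\|^2\,\frac{dz}{\varrho^2}\,d\lambda(\varrho),\qquad
v^{z,\varrho}_i=f_i\sqrt{w_i}\,e^{-(2|x_i-z|^2+r_i^2)/\varrho^2},
\]
where the wells with $t_a<c/2$ are omitted from $v=v^{z,\varrho}$.

Let $y$ be of type (iii), $\varrho\ge\gamma e^{-h}$ and $|z-y|\le\delta\varrho$. No well in $B_y$ contributes to $v$, because (i) fails. Outside $B_y$ the Gaussian is doubly exponentially small, while the indices with $f_i\neq0$ have total weight at most $e^{CW}$ in any square of side $\varrho$. So $\|v\|^2\le4\pi\gamma(1-10\delta+o(1))$. We also have
\[
P(y,y)\le K(y,y)\le U(y)\,\frac{1+6\delta+o(1)}{4\pi\gamma}.
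\]
Hence $(Qv)(y)\ge v(y)-P(y,y)^{1/2}\|v\|\ge\delta\sqrt{U(y)}$. Square this and integrate over $z$, $\varrho$, $y$ and $s$. The claim follows.

\paragraph{The bound on $M_{j-1}$.}
Let $b$ be dissolved already for $j-1$, because of the well $a$. By (A4), $10W_0<n_a-n_b\le W/10$. For given $a$ there are at most $C$ such $b$ for each value of $n_b$. So the wells $b$ for which $a$ is dissolved have total weight $\sum\phi_b\le\eps M_j$. Suppose that $a$ is kept. By (A1), the part of the core of $b$ with height in $[n_b-0.1/\gamma,n_b+0.3/\gamma]$ has mass at least $(12-20e^{-0.6})\gamma-\eps\ge\gamma$. All of it is of type (i). This proves the bound.

\paragraph{The bound on $I$.}
Call the points that are not bad \emph{good}. It remains to show that their cost is at most $C$ times that of the bad points. We claim:
\begin{equation}\label{claim}
\text{if $y$ is good, the bad points in $B(y,R_y/4)$ have cost at least $\delta e^{2\gamma h}$.}
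\end{equation}
Granting this, choose a maximal family of good points $y'$ with disjoint discs $B(y',R_{y'}/4)$, in order of decreasing height. Every good $y$ is within $R_y/2$ of a chosen point of at least the same height. The good points of one generation that are attached to $y'$ have mass at most $C\gamma$, since (ii) fails for the lowest of them. Summed over generations, their cost is at most $Ce^{2\gamma h(y')}$. With (\ref{claim}) this gives the assertion.

We prove (\ref{claim}) by descending induction on the height. Suppose that $B(y,e^{-h+6c/\gamma})$ contains a good point of height at least $h+\delta/\gamma$. Then the claim for that point implies the claim for $y$. So suppose there is none and that (\ref{claim}) fails. Let $n=\lceil h-c/\gamma\rceil$, $r=e^{-n}$ and $B^*=B(y,re^{4c/\gamma})$. We show that $(y,n)$ was admissible at the end of stage $n$, which is impossible. In the rest of this section the constants $C$ are absolute.

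The part of $U$ in $B^*$ of height at least $h+\delta/\gamma$ is bad, and so is the part coming from dissolved wells. Their cost is less than $\delta e^{2\gamma h}$. The part of height below $h-8c/\gamma$ has mass $\eps$. Since (iii) fails, $V_0$ has mass at least $4\pi\gamma(1-C\delta)$ in $B_y$ at the remaining heights. This gives (A3). Since (ii) fails, its mass at these heights in $B^*\setminus B_y$ is at most $Cc\gamma$.

Let $b$ be any well with $n_b\le n+2c/\gamma$. By (A1) for $b$ and H\"older's inequality, $V_0$ has mass at most $3\gamma$ in $B_y\cap B(x_b,e^{-n_b+4c/\gamma})$. So $B_y$ is not contained in the latter disc, and $d_b(y)\ge0.9\,e^{-n_b+4c/\gamma}$. Consequently the wells created after stage $n$ reach $B^*$ only with their tails, and $V_0\le V'\le V_0+C\eta/|B^*|$ on $B^*$. Now (A1) follows.

For (A2) use the Sobolev-Poincar\'e inequality on $B(y,2r)$ in the form
\[
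\int v|u-\bar u|^2\le\frac C\alpha\Big(r^{2\alpha}\int v^{1+\alpha}\Big)^{1/(1+\alpha)}\int|\nabla u|^2,\qquad0<\alpha\le1 .
\]
Take $\alpha=\gamma$ for the part of $V'$ of height at least $h+\delta/\gamma$, and $\alpha=\gamma/c$ for the rest. The resulting constant is $C(\delta+c)\le10^{-3}$.

Finally, suppose that a well $b$ violates (A4). The distance bound above forces $n+2c/\gamma<n_b\le n+10W_0$. If $b$ is kept, then $y$ is of type (i). If $b$ is dissolved, its core alone verifies (\ref{claim}). Both are excluded. This proves Lemma \ref{gain}. \qed

\section{Proof of the domination theorem}\label{sec5}
Fix $s$ and let $n=\lfloor s\rfloor$. A \emph{square} is now one of the grid $e^{-n}\mathbb Z^2$. We divide $V$ into five parts:
\begin{itemize}
\item the set $\cA$ of kept wells with $|S_a-s|\le3W$, whose discs $B_a'$ are disjoint;
\item the set $\cF$ of kept wells with $S_a>s+3W$ that have no other well $b$ with $|S_b-S_a|\le1$ and $\mu_ad_{ab}<\gamma(S_a-s)/10$;
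\item the \emph{active} part of $U$, where $|h-s|\le H$;
\item the \emph{low} part, consisting of $U$ where $h<s-H$, and of the kept wells and the dust with $S_a<s-3W$;
\item the \emph{old} part $V^{\rm old}$, consisting of $U$ where $h>s+H$, the other kept wells with $S_a>s+3W$, and the other dust.
\end{itemize}
The low part is bounded by $\eps\mu^2$. A kept well is old only when $e^{-\gamma(S_a-s)}\le Ce^{-2\gamma W}\rho_a$. Integrating over $s$ and using (\ref{rho}), we get
\begin{equation}\label{old}
\int e^{\gamma s}\!\int(V^{\rm old})^{1+\gamma/2}dx\,ds+\int\phi(s)\!\int V^{\rm old}dx\,ds\le\Pi e^{-\gamma H}\cR .
\end{equation}
Let $N^{\rm old}(s)$ be the number of Birman-Schwinger eigenvalues of $V^{\rm old}$ above $e^{-\gamma H/4}$. The bound $L_{\gamma/2,2}\le C/\gamma$ and (\ref{old}) give $\int\phi'N^{\rm old}ds\le\eps\cR$. So it suffices to prove $N-N^{\rm old}\le\tr P$.

Consider those $g$ for which $g/\sqrt V$ lies in the spectral subspace of $\sqrt VG\sqrt V$ above one and is orthogonal to these $N^{\rm old}$ eigenfunctions. Call a kept well \emph{deep} if $S_a\ge s+W$. We also require that $g$ has integral zero on each deep well. To such a $g$ we associate, linearly, a vector $\bq$ whose coordinates at the deep wells are left free. We shall show that
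\begin{equation}\label{goal}
\langle\bq,(K-1)\bq\rangle\ge\tfrac12\cM[g]+\sum_{a\ \rm deep}\bq_a^2 .
\end{equation}
Counting dimensions then gives $N-N^{\rm old}\le\tr P$.

\paragraph{Step 1: The vector $\bq$.}
Let $g_U$ be the active part of $g$, and $g^{(a)}$ its part on the well $a$. Call $a\in\cA$ \emph{charged} if $\mu r_a\le1$ and $a$ is not deep. In that case write $g^{(a)}=q_ag_a+g_a^\perp$ with $\int g_a^\perp=0$. For all other wells put $q_a=0$. With $k_i=k((l_i-s)/W)$ put $\bq_a=q_a/k_a$ at charged wells and $\bq(y)=g_U(y)/(k_y\sqrt{w_y})$ at active points. The other coordinates, except the deep ones, are zero.

Fix a smooth $0\le\chi\le1$ with $\chi(0)=0$ and $\chi(t)=1$ for $|t|\ge1$. For dressed wells put
\[
p_a=(1-\chi(S_a-s))q_a,\qquad\tau_a=\min(1,|S_a-s|).
\]
For bare wells put $p_a=0$ and $\tau_a=1$. Only the coefficients $p_a$ require exact treatment. Let $\hat q=q-p$, $\hat g_a=g^{(a)}-p_ag_a$ and $\hat g=g-\sum p_ag_a$. Let $Y_U=\int w_y^{-1/2}g_U(y)Y_y\,dy$, and put
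\begin{gather*}
\cN'=\Big\|g-g_U-\sum q_ag_a\Big\|_V^2,\\
\cN=\cN'+\|g_U\|_V^2+\sum\tau_a^2q_a^2+\Big\|\sum\hat q_aY_a\Big\|^2+\|Y_U\|^2 .
\end{gather*}

The function $\chi(Wt)k(t)$ vanishes at $0$, and the square of its $H^2$ norm is at most $CW^3$. By Bessel's inequality in the reproducing kernel space of $k$,
\[
k\big((l_i-l_{i'})/W\big)\ge k_ik_{i'}\big(1+\gamma^4\chi(l_i-s)\chi(l_{i'}-s)\big)
\]
as kernels. Multiplying by $(1+\vartheta)\circ A$, we find
\[
\langle\bq,K^0\bq\rangle\ge\Big\|\sum q_aY_a+Y_U\Big\|^2+\frac{\gamma^9}C\Big(\Big\|\sum\hat q_aY_a\Big\|^2+\|Y_U\|^2\Big).
\]
The number $K_{aa}-K^0_{aa}-1$ is at least $-1$, and it exceeds $1$ when $t_a\ge C$. For $t_a\le C$ we have $1-k_a^2\le C\gamma^{1/2}t_a^2$. So in the diagonal terms we may replace $\bq_a$ by $q_a$, with a loss $o(1)\min(t_a^2,1)q_a^2$. For charged wells $t_a\ge-1$, so $\Lambda(t_a)-1-t_a\ge\min(t_a^2,1)/C$. Lemma \ref{well}(a), (b), (d) now give
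\begin{align}
\langle\bq,(K-1)\bq\rangle&-\sum_{a\ \rm deep}\bq_a^2-\cM[g]\notag\\
\ge{}&-\mathcal E+\langle\bq,\cL\bq\rangle+\sum(e_b-\beta\cB_{bb})p_b^2+\gamma^{10}\cN\label{slack}\\
&+\tfrac14\cN'+\tfrac12\gamma^{1/3}\|g_U\|_V^2+\tfrac13C_1\gamma^{1/2}\sum m_aq_a^2,\notag
\end{align}
where $\mathcal E$ is the error in the off-diagonal terms,
\[
\mathcal E=\|g\|_G^2-\sum_{a\in\cA}\|g^{(a)}\|_G^2-\Big\|\sum q_aY_a+Y_U\Big\|^2+\sum q_a^2\|Y_a\|^2 .
\]
Substitute $q=p+\hat q$ and $g=\sum p_bg_b+\hat g$, and write $\mathcal E=\mathcal E_0+\mathcal E_1+\mathcal E_2$ according to the degree in $p$. Thus $\mathcal E_2=\sum_{a\ne b}\theta_{ab}(s)A_{ab}p_ap_b$.

\paragraph{Step 2: The wells in $\cF$.}
Those with $S_a\in[l,l+1)$, $l\in\mathbb Z$, have mutual distances at least $R_le^{-l}/C$, where $R_l=\gamma(l-s)$. Let $\varpi$ be the sum of their weights $\varpi_a$. On each cell of a grid of side $R_le^{-l}$ we have $\|\varpi\|_1\le\eps e^{-2l}$ and $\|\varpi\|_2\le\eps e^{-l}$. Subtract the mean of $F$ on each cell and use $H^{1/2}\subset L^4$. This gives
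\begin{equation}\label{cell}
\int\varpi|F|^2\le\eps\big\langle F,(R_l^{-2}+e^{-l}\sqrt{-\Delta})F\big\rangle .
\end{equation}
The same holds with $10^5$ replaced by $10^4$ in $\varpi_a$. For $V_\cF^\perp=\sum_{\cF}V_a^\perp$ we conclude that
\begin{equation}\label{F}
\begin{gathered}
V_\cF^\perp[u]\le\eps\|\nabla u\|\big(\|\nabla u\|+e^{-s-3W}\|\nabla^2u\|\big),\\
V_\cF^\perp[u]\le\tfrac1{50}\|\nabla u\|^2 .
\end{gathered}
\end{equation}
The first bound is (\ref{cell}) summed over $l$. For the second, group the wells by $S_a\in[iW,(i+1)W)$. For each group split $u$ at the frequencies $e^{iW}$ and $e^{(i+2)W}$. On the lowest piece use (\ref{cell}). On the middle piece use $\sum\varpi_a\le2\cdot10^{-3}$, which holds because the discs of a group are disjoint. On the highest piece use $\sum V_a\le e^{(2i+3)W}$. The sum over $i$ is at most $(0.012+\eps)\|\nabla u\|^2$.

\paragraph{Step 3: The terms without $p$.}
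We claim that $\|\hat g\|_G^2\le\Pi\cN$ and
\begin{equation}\label{E0}
\mathcal E_0\le\eps\cN+\tfrac1{10}\cN'+\gamma^{1/2}\|g_U\|_V^2+C\gamma^{1/2}\sum m_aq_a^2 .
\end{equation}
For $a\in\cA$ write $\hat g_a=f_a+z_a$. Here $z_a$ is the part of $\hat g_a$ on the tail, minus the same integral spread uniformly over $B_a$. Then $f_a$ lives in $B_a$. By Lemma \ref{well}(b), $\|\sum z_a\|_G^2+\sum\|z_a\|_G^2\le\eps\cN$.

Let $Xf=e^{t\Delta/2}f$, so that $\|Xf\|=\|f\|_G$. Put $Z_a=Xf_a-\hat q_aY_a$, $Z_U=Xg_U-Y_U$ and $\zeta_a=X^*Z_a$. The heat semigroup is a contraction, so
\[
\|Z_U\|^2\le\int g_U^2\int_0^\infty(1-e^{-r_y^2/4t})^2dt\,dy\le C\eta\|g_U\|_V^2 .
\]
Put $\lambda_a=\sqrt\gamma\|\hat g_a\|_V$. Then $\int|f_a|\le C\lambda_a$, and $\int f_a=\hat q_a\sqrt{w_a}$ whenever $\mu r_a\le1$. Use the mean value theorem if $\mu r_a\le1$, and the decay of $K_0$ otherwise. For $d_a\ge2r_a$ and $a\ne b$ we get
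\begin{align*}
|\nabla\zeta_a|+(\mu+d_a^{-1})|\zeta_a|&\le C\lambda_ar_ad_a^{-2}e^{-\mu d_a/4},\\
|\langle Z_a,Z_b\rangle|&\le C\lambda_a\lambda_br_ar_bd_{ab}^{-2}e^{-\mu d_{ab}/4}.
\end{align*}
By (\ref{radius}) we also have $|\zeta_a|\le C\lambda_a$ everywhere outside $B_a$.

Let $r_a'\ge r_a/\eta$ be the radius of $B_a'$, and let $b_a=r_a'(r_a'+d_a)^{-2}e^{-\mu d_a/4}$. Then $\int b_a|F|$ is at most $CWr_a'$ times the infimum over $B_a'$ of the maximal function of $F$. These discs are disjoint, so $\|\sum\lambda_ab_a\|_2^2\le\Pi\sum\lambda_a^2$. Take cutoffs $\chi_a$ that vanish on $\frac12B_a'$ and equal $1$ outside $B_a'$. It follows that
\[
\sum_{a\ne b}|\langle Z_a,Z_b\rangle|\le\eps\cN,\qquad
\Big\|(-\Delta+\mu^2)^{1/2}\sum\chi_a\zeta_a\Big\|_2^2\le\eps\cN .
\]
Since $\|Z_a\|\le\Pi\lambda_a$, the definition of $\cN$ now gives $\|\sum f_a\|_G^2+\|g_U\|_G^2\le\Pi\cN$. Put $\bar g=\sum f_a+g_U$. Up to $\eps\cN$, the contribution of $\cA$ and $g_U$ to $\mathcal E_0$ is
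\[
2\sum_a\langle\zeta_a,\bar g-f_a\rangle-\sum_{a\ne b}\langle Z_a,Z_b\rangle
=2\sum_a\langle(1-\chi_a)\zeta_a,g_U\rangle+O(\eps\cN).
\]
In the last sum, the integral over $B_a'\setminus B_a$ is at most $C\lambda_a\sqrt{m_a}\|g_U1_{B_a'}\|_V$, which is allowed in (\ref{E0}). By (\ref{U}), active points lie in $B_a$ only if $s\ge n_a+2H$. Then $\zeta_a=Gf_a$, and by (\ref{one}) and (A1) the integral over $B_a$ is at most $\eps\|\hat g_a\|_V\|g_U1_{B_a}\|_V$.

The old and low parts of $g$ have $\|\cdot\|_G^2\le\eps\cN'$. The part $g_\cF$ on $\cF$ has $\|g_\cF\|_G^2\le\cN'/50$ by (\ref{F}). The same bound holds for the part on the deep wells of $\cA$, by Lemma \ref{well}(b). Let $g'$ be the sum of $g_U$ and the other $\hat g_a$, $a\in\cA$. It lives where $V\le e^{2s+4W}$, so $\|\nabla^2Gg'\|\le e^{s+2W}\|g'\|_V$. The first bound in (\ref{F}) then gives $|\langle g_\cF,Gg'\rangle|\le\eps\cN$. Cauchy-Schwarz handles the remaining cross terms, and the claim follows.

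\paragraph{Step 4: The terms linear in $p$.}
Let $p_b\ne0$, so that $b$ is dressed and $|S_b-s|<1$. Put $u_b=Gg_b$ and $\xi_b=u_b-X^*Y_b$. Let $\Box$ be a square and write $\kappa=\kappa(\mu\dist(x_b,\Box))$. From Lemma \ref{well}(c) and the form of $T_b$,
\begin{equation}\label{ub}
\begin{gathered}
\|u_b\|_\infty+\|\nabla u_b\|_2\le\Pi\kappa,\quad\|\nabla^2u_b\|_2\le e^{s+W}\kappa\quad\text{on }\Box,\\
\|\xi_b\|_\infty+\|\nabla\xi_b\|_2\le\eta\Pi\kappa\quad\text{on }\Box\setminus\tfrac12B_b' .
\end{gathered}
\end{equation}
Call $a\in\cA$ \emph{shallow} if $S_a<n-5$. Let $V^\sharp$ be the sum of the tails of the shallow wells, the low wells and the low dust. Define
\begin{align*}
\cS&=\sum_{a\in\cO_n}c_{na}\Big(\sum_{b\ne a}|p_b|\kappa(\mu d_{ab})\Big)^2,\\
e_b'&=\int\big(C\gamma^{1/2}U1_{B_b^c}+\Pi V^{\rm old}+\Pi V^\sharp\big)e^{-\mu d_b}
+\eta^{1/2}\sum_{a\ \rm shallow}e^{-\mu d_{ab}/2}.
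\end{align*}
We claim that
\begin{equation}\label{E1}
\mathcal E_1\le\gamma^{11}\cN+\tfrac1{10}\cN'+\gamma^{1/2}\|g_U\|_V^2+\eps\cS+\sum e_b'p_b^2 .
\end{equation}
We use repeatedly that a square containing a well $a\ne b$ with $S_a\ge n-5$ contains a member of $\cO_n\setminus\{b\}$ of level at most $S_a$.

\emph{Parts outside $\cA\cup\cF$.} By (\ref{U}), active points lie outside $B_b$ and have $r_y\le Cd_b(y)$ when $\mu d_b(y)\le1$. With (\ref{radius}) this gives
\[
|u_b(y)-\sqrt{w_b}G(D_{by})|\le C\sqrt\gamma\,e^{-\mu d_b(y)} .
\]
Low points of $U$ have $\mu d_b\ge1$, so $u_b$ itself obeys this bound there. On the other low parts and on the old part use $|u_b|\le\Pi e^{-\mu d_b}$. Cauchy-Schwarz gives terms allowed in (\ref{E1}).

\emph{Wells in $\cA$.} For $a\ne b$ the coefficient of $2p_b$ is
\[
\langle\xi_b,f_a\rangle+\langle Y_b,Z_a\rangle+\langle u_b,z_a\rangle .
\]
If $\mu r_a>1$, then $a$ is shallow. The first two terms then add up to $\langle u_b,f_a\rangle$, which is at most $\eta\Pi\lambda_ae^{-\mu d_{ab}/2}$.

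Now consider the wells with $\mu r_a\le1$. By Step 3, the sum of their $f_a$ has $\|\cdot\|_G^2\le\Pi\cN$. Multiply $\xi_b$ by a cutoff that equals $1$ on their discs $B_a$, $a\ne b$, and vanishes on $\frac12B_b'$ and at distance $1/\mu$ from these discs. By (\ref{ub}), the sum over $b$ of $p_b$ times these functions has $(-\Delta+\mu^2)$-energy at most
\begin{equation}\label{energy}
\eps\cS+\eta\Pi\sum_bp_b^2\sum_{a\ \rm shallow}e^{-\mu d_{ab}/2}.
\end{equation}
This controls the first term. The second is at most $C\lambda_ar_a(\mu+d_{ab}^{-1})\kappa(\mu d_{ab})$. For shallow $a$ this is at most $C\eta\lambda_ae^{-\mu d_{ab}/2}$. For the other wells in one square we have $\sum_ar_a^2(\mu+d_{ab}^{-1})^2\le\eps$, since the discs $B_a'$ are disjoint. So the second term, too, is controlled by (\ref{energy}).

In the third term use Lemma \ref{well}(b) and (\ref{ub}) if $a$ is not shallow. The weights $e^{-10^5\mu_ad_a}$ then decay faster than $e^{-10\mu d_a}$, and the sum is at most $\eps\sqrt{\cN\cS}$. If $a$ is shallow, apply Cauchy-Schwarz directly. The tail produces $V^\sharp$, and the uniform part of $z_a$ produces the last term of $e_b'$.

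\emph{Wells in $\cF$.} Put $u=\sum p_bu_b$. Then $|\langle u,g_\cF\rangle|^2\le\cN'V_\cF^\perp[u]$. For the wells in a square $\Box$ apply (\ref{cell}) to $F=e^{-10\mu\dist(\cdot,\Box)}\nabla u$, and sum over their levels. If $S$ is the smallest of these levels, (\ref{ub}) bounds the result by
\[
\frac\eps{S-s}\Big(\sum_b|p_b|\kappa\big(\mu\dist(x_b,\Box)\big)\Big)^2 .
\]
Hence $V_\cF^\perp[u]\le\eps\cS$, and (\ref{E1}) is proved.

\paragraph{Step 5: The terms quadratic in $p$.}
Only wells with $S_a\le s+9$ occur in $\cL$. For these, $|\bq_a-p_a|\le C\tau_a|q_a|$. Also $\min(1,|s-S_{ab}|)\le\tau_a+\tau_b$. By (\ref{theta}), the part of $\langle\bq,\cL\bq\rangle$ containing $\theta$ differs from $\mathcal E_2$ by at most
\[
\eps\sum A_{ab}\,\tau_a|q_a|\big(|p_b|+\tau_b|q_b|\big)\le\eps(\cN+\cS),
\]
where the sum is over the pairs for which $\theta_{ab}$ was defined.

Next compare the $(a,b)$ term of the part containing $\cB$ with $-\beta\cB_{ab}p_ap_b$. Write $R=R_{ab}$. If $s-S_{ab}\ge-1/(1+R)$, then
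\[
|A_{ab}(s)/A_{ab}(S_{ab})-1|\le C(1+R)(\tau_a+\tau_b).
\]
So the difference is at most $C\beta(1+R)\cB_{ab}\tau_a|q_a|(|p_b|+\tau_b|q_b|)$, plus the symmetric term. If $s-S_{ab}<-1/(1+R)$, then $\tau_a,\tau_b\ge1/(1+R)$. By (\ref{Bab}) the difference is then at most $\beta\Pi e^{-R/30}\tau_a\tau_b|q_aq_b|$. Since $\cB$ is positive semidefinite, (\ref{Bab}) also gives
\[
(1+R)^6\cB_{ab}^2\le\Pi(\cB_{aa}+\cB_{bb})e^{-R/2}.
\]
Cauchy-Schwarz now yields
\begin{equation}\label{E2}
\mathcal E_2-\langle\bq,\cL\bq\rangle\le\beta\sum_{a\ne b}\cB_{ab}p_ap_b+\beta^{1/2}\Pi\cN+\eps\cS+\sum e_b''p_b^2
\end{equation}
with numbers $e_b''\ge0$, independent of $s$, such that $\sum\phi_be_b''\le\beta^{3/2}\Pi\cG$.

\paragraph{Step 6: Repulsion.}
We show that
\begin{equation}\label{rep}
\langle p,\cB p\rangle\le\Pi\big(\cM[g]+\cN\big).
\end{equation}
Because $g$ lies in the positive spectral subspace, $\cM(g,f)^2\le\cM[g]\,\|f\|_G^2$ for every $f$. Let $|n'-s|\le4$. The set $\cO_{n'}$ has at most $C$ members per square. So Schur's test gives $\|\sum_{a\in\cO_{n'}}\alpha_ag_a\|_G^2\le\Pi\sum\alpha_a^2/c_{n'a}$ for all real $\alpha_a$. By duality
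\[
\sum_{a\in\cO_{n'}}c_{n'a}\cM(g,g_a)^2\le\Pi\cM[g].
\]
The same sum with $\hat g$ in place of $g$ is at most $\Pi(\|\hat g\|_G^2+\|\hat g\|_V^2)\le\Pi\cN$. Finally,
\[
\cM(g-\hat g,g_a)=\sum_{b\ne a}p_b\langle g_a,Gg_b\rangle+O(\tau_a|p_a|).
\]
Multiply by $\omega(s-n')$, and replace $s$ by $S_b$ in the term $b$. By (\ref{far}) the change in that term is at most $\Pi\tau_b|p_b|e^{-\mu d_{ab}/6}$. Summing over $a$ and $n'$ gives (\ref{rep}).

\paragraph{Step 7: The choice of $e_b$.}
Put $v_{ab}=\kappa(\mu_bd_{ab})$ if $b\ne a$ is kept and dressed with $|S_b-n|\le2$, and $v_{ab}=0$ otherwise. For $p_b\ne0$ and $b\ne a$ we have $\kappa(\mu d_{ab})\le v_{ab}+C\tau_be^{-\mu d_{ab}/4}$. Hence
\[
\cS\le C\cN+2\sum_b\cS_{nb}p_b^2,\qquad\cS_{nb}=\sum_{a\in\cO_n}c_{na}v_{ab}\sum_{b'}v_{ab'} .
\]
Let $e_b$ be the supremum of $e_b'+e_b''+\eps\cS_{nb}$ over $|s-S_b|\le1$. Choose $C_1$ large, and choose the exponent in $\beta$ so large that $\beta^{1/2}\Pi\le\gamma^{11}$ for all the bounds $\Pi$ above. Then (\ref{slack}), (\ref{E0}), (\ref{E1}) and (\ref{E2}) show that the left side of (\ref{slack}) is at least $\frac12\gamma^{10}\cN-\beta\langle p,\cB p\rangle$. Together with (\ref{rep}) this is (\ref{goal}).

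It remains to bound $\sum\phi_be_b$. First,
\begin{equation}\label{crowd}
\sum_n\phi(n)\sum_b\cS_{nb}=\sum_n\phi(n)\sum_{a\in\cO_n}c_{na}\Big(\sum_bv_{ab}\Big)^2\le\Pi\cG .
\end{equation}
To see this, fix $n$ and $a$, and let $R$ be the smallest of the numbers $\mu_bd_{ab}$ with $v_{ab}\ne0$. The wells with $\mu_bd_{ab}>2R$ contribute at most $C\kappa(R)$ to $\sum_bv_{ab}$. If the number of the other wells is below a large constant, then $(\sum_bv_{ab})^2\le C\sum_bv_{ab}^2$, and (\ref{far}) applies. If not, two of them satisfy $\mu_bd_{bb'}\le R/2$. Then $\cB_{bb}\ge\kappa(R/2)^2/\Pi$, and
\[
\Big(\sum_{b''}v_{ab''}\Big)^2\le C(1+R)^4e^{-2R}\le\Pi\cB_{bb}e^{-\mu_bd_{ab}/4}.
\]
The right side is summable over $a\in\cO_n$. This proves (\ref{crowd}).

Next we treat $e_b'$, using $\mu\ge\mu_b/3$. The old part contributes $\eps\cR$, by (\ref{old}) and because $V^{\rm old}$ decreases with $s$. At a point $y$ where $V\ge T_b$ we have
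\begin{equation}\label{hole}
e^{-\mu_bd_b(y)/18}\le C\big(V(y)/\eta\mu_b^2\big)^{10^{-8}} .
\end{equation}
Sum over levels, using (\ref{U}) and (\ref{hole}) where $\mu_b^2\ge U/\eta$. We find
\[
\sum_b\phi_b1_{B_b^c}\,e^{-\mu_bd_b/3}\le CU^\gamma/\gamma\qquad\text{on }\{U>0\}.
\]
So $U$ contributes at most $C\gamma^{1/2}I$.

The remaining terms of $e_b'$ come from wells $a$ with $S_b-S_a\ge4$, and we charge them to $a$. Consider the wells $b$ with $S_b-S_a\in[l,l+1)$. Each term contains a factor at most $e^{-\mu_bd/6}$, which we split into three equal factors. One of them makes the sum over $b$ bounded. The second is at most $e^{-3\mu_ad}$. As $\int V_ae^{3\mu_ad_a}\le1$, it produces $C(1+l)\rho_a$.

If $a$ is shallow, then $l\le3W+1$ and there is a further factor $\eta^{1/2}$, either explicit or from the mass of the tail. If $a$ is low, then $l\ge3W-2$ and $b$ was created before $a$. On the support of $V_a$ we then have $T_b\le V\le e^{2S_a+W}$. So by (\ref{hole}) the third factor is at most $Ce^{-10^{-8}l}$. In both cases the sum over $l$, with the weight $\phi_b\le C\phi_ae^{2\gamma l}$, is at most $\eps\phi_a\rho_a$. By (\ref{rho}) the total is $\eps\cR$. This proves Theorem \ref{dom}, and the proof of Theorem \ref{main} is complete. \qed

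\end{document}
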